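\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\Ev}{\mathsf{Ev}}
\newcommand{\GW}{\mathsf{GW}}
\newcommand{\PT}{\mathsf{PT}}
\newcommand{\bZ}{\mathsf{Z}}
\newcommand{\bG}{\mathsf{G}}
\newcommand{\bA}{\mathsf{A}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\dd}{\partial}

\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}{Proposition}
\newtheorem{Lemma}{Lemma}
\newtheorem{Corollary}{Corollary}

\begin{document}
\title{The logarithmic Gromov-Witten/stable pairs correspondence for toric pairs and complete intersections}
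\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the equivariant descendent Gromov-Witten/stable pairs correspondence for every nonsingular projective toric 3-fold relative to any union of toric divisors. We then show that the logarithmic descendent correspondence for all simple normal crossings divisors follows from the case of nonsingular divisors. As an application, the correspondence is established for every nonsingular complete intersection 3-fold with an arbitrary simple normal crossings boundary, for example $\PP^3$ with five planes.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{The logarithmic GW/PT correspondence}

\subsection{Pairs}

A \emph{pair} $(Y|\dd Y)$ is a connected nonsingular complex projective variety together with a simple normal crossings divisor, possibly empty. We often write just $Y$. Let $D_i$ be the components of $\dd Y$, let $\Sigma(Y)$ be the cone complex, and let $x_i$ be the piecewise linear function on $\Sigma(Y)$ attached to $D_i$. Every stratum is again a pair.

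A \emph{log modification} of $Y$ is the pair given by a nonsingular projective subdivision of $\Sigma(Y)$. Iterated blow-ups of strata are cofinal among these. The direct limit of their rational cohomology rings is denoted by $H^*_{\log}(Y)$.

A \emph{toric pair} is a toric variety whose boundary is a union of toric divisors. The boundary is \emph{full} if it contains all of them. A \emph{toric bundle} over a pair $B$ is the bundle associated to a split torus torsor and a toric pair, with boundary coming from both the fiber and the base. A bundle $\PP(L\oplus\cO)\to B$ is a \emph{tube} if both sections are in the boundary, and a \emph{cap} if exactly one is. We abbreviate
$$\bA=(\PP^1|\infty),\qquad \bG=(\PP^1|0,\infty),\qquad \Pi=(\PP^1|0,1,\infty).$$

A \emph{type} $\Lambda=(\beta;v_1,\dots,v_\ell)$ consists of a class $\beta\in H_2(Y,\Z)/\text{torsion}$, effective or zero, and nonzero integral points $v_k\in\Sigma(Y)$, the \emph{legs}, such that
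$$\sum_k x_i(v_k)=\beta\cdot D_i\quad\text{for all } i.$$
There are finitely many types of bounded degree. A type is \emph{transverse} if each leg $v_k$ lies on the ray of a component $D_{v_k}$. Every type becomes transverse on some log modification. For a transverse type of a 3-fold, the evaluation space is the pair
$$\Ev_{r,\Lambda}=Y^r\times\prod_{k=1}^\ell D_{v_k}\,.$$

\subsection{Gromov-Witten theory}

Let $\Lambda$ be transverse, let $d_\beta=\int_\beta c_1(T_Y)$, and let $\alpha=(\alpha_1,\dots,\alpha_r)$ be a sequence of positive integers. Consider logarithmic stable maps of type $\Lambda$ with $r$ interior markings. The domains may be disconnected, but no connected component may be contracted. We set
$$\GW_\Lambda(\alpha)=(-iu)^{d_\beta+\ell-\beta\cdot\dd Y}\sum_g u^{2g-2}\,\ev_*\Big(\prod_{k=1}^r\psi_k^{\alpha_k-1}\cap[\overline M'_{g,r,\Lambda}]^{\vir}\Big).$$

\subsection{Stable pairs theory}

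Logarithmic stable pairs are constructed in \cite{MR1}. Let $P_{n,r}$ be the $r$-fold logarithmic fiber power of the universal expansion over the moduli space with invariants $(\beta,n)$. Let $\mathbb F_k$ be the universal sheaf on the $k^{th}$ factor. We set
$$\PT_\Lambda(\alpha)=(-q)^{-d_\beta/2}\sum_n q^n\,\ev_*\Big(\prod_{k=1}^r\ch_{\alpha_k+1}(\mathbb F_k)\cap[P_{n,r}]^{\vir}\Big).$$
Here $\ev_*$ includes the logarithmic Nakajima correspondence of \cite{MR2} for the contact orders of $\Lambda$, with the sign conventions used there.

Both push-forwards are taken to a log modification of $\Ev_{r,\Lambda}$ over which the evaluation maps are combinatorially flat. One such modification works for all $g$ and $n$, since only finitely many combinatorial types of marked Chow 1-complexes occur \cite{MR2}. On finer modifications the classes are given by pull-back. So the coefficients of the two series lie in a finite-dimensional subspace of $H^*_{\log}(\Ev_{r,\Lambda})$. They are invariant under deformations and log modifications of $Y$ \cite{AW,MR1,MR2}. In particular, they are defined for all types.

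\subsection{Descendent correspondence}

Pandharipande and Pixton \cite{PP1} construct a universal matrix
$$\widetilde{\mathsf K}_{\alpha,\widehat\alpha}\in\Q[i,c_1,c_2,c_3]((u))$$
indexed by partitions. We evaluate it at the Chern classes of $T_Y(-\log\dd Y)$. The corrected series $\overline{\GW}_\Lambda(\alpha)$ is a sum over set partitions $\mathcal P$ of $\{1,\dots,r\}$ and over partitions $\widehat\alpha_S$, $S\in\mathcal P$. To form a summand, restrict $\GW_\Lambda(\bigsqcup_S\widehat\alpha_S)$ to the logarithmic diagonal on which the markings of each $\widehat\alpha_S$ coincide. Then multiply by $\prod_S\widetilde{\mathsf K}_{\alpha_S,\widehat\alpha_S}$ and push forward along the logarithmic diagonal $Y^{\mathcal P}\to Y^r$. We will use the triangularity
\begin{equation}\label{tri}
\overline{\GW}_\Lambda(\alpha)=(iu)^{r-|\alpha|}\,\GW_\Lambda(\alpha)+\text{terms with }|\widehat\alpha|<|\alpha|.
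\end{equation}
There are no corrections in the primary case, when all $\alpha_k=1$.

We say that \emph{the correspondence holds for} $(Y|\dd Y)$ if, for all $\Lambda$ and $\alpha$,
\begin{enumerate}
\item[(i)] $\PT_\Lambda(\alpha)$ is the expansion of an element of $H^*_{\log}(\Ev_{r,\Lambda})\otimes\Q(\sqrt{-q})$,
\item[(ii)] $\PT_\Lambda(\alpha)=\overline{\GW}_\Lambda(\alpha)$ under the substitution $\sqrt{-q}=e^{iu/2}$.
\end{enumerate}
Maulik and Ranganathan \cite{MR2} conjecture the logarithmic descendent correspondence for every pair. Their numerical statement is obtained from (i) and (ii) by pairing with insertions. We allow all classes of $H^*_{\log}(\Ev_{r,\Lambda})$ as insertions, including odd classes and classes which couple different points. For nonsingular $\dd Y$, this is the relative conjecture of \cite{PP2} with insertions on the relative product, as in \cite{Ob}.

Our first result concerns toric pairs. Let $T$ be the 3-dimensional torus.

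\begin{Theorem}\label{Ttoric}
The $T$-equivariant descendent correspondence holds for every toric 3-fold pair.
\end{Theorem}

Theorem \ref{Ttoric} is the starting point for two results outside the toric setting.

\begin{Theorem}\label{Tred}
If the correspondence holds for all 3-fold pairs with nonsingular boundary, then it holds for all 3-fold pairs.
\end{Theorem}

\begin{Theorem}\label{Tci}
The correspondence holds for $(Y|\dd Y)$ in each of the following cases.
\begin{enumerate}
\item[(i)] $Y\subset\PP^N$ is a nonsingular complete intersection 3-fold, and $\dd Y$ is any simple normal crossings divisor.
\item[(ii)] $Y$ is birational to such a complete intersection or to $C\times\PP^2$ for a curve $C$, and all components of $\dd Y$ are birationally ruled.
\end{enumerate}
\end{Theorem}

No positivity is assumed in Theorem \ref{Tci}, and the result is new already for primary insertions. The pair formed by $\PP^3$ and five planes is singled out as an open case in \cite{MR4}.

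\subsection{Earlier results}\label{earlier}

The correspondence was conjectured for ideal sheaves in \cite{MNOP} and for stable pairs in \cite{PT}. The equivariant primary correspondence for toric 3-folds without boundary is the main theorem of Maulik, Oblomkov, Okounkov, and Pandharipande \cite{MOOP}. Pardon \cite{Par} has proven the primary correspondence without boundary whenever $-K_Y$ is nef.

We use three later extensions of \cite{MOOP}, all $T$-equivariant. Each is a special case of Theorem \ref{Ttoric}.
\begin{enumerate}
\item[(A)] The primary correspondence holds for toric pairs, with arbitrary logarithmic insertions \cite[Theorem A]{MR4}. We need only $r=0$.
\item[(B)] The descendent correspondence holds for projective toric 3-folds with empty boundary \cite{PP1}.
\item[(C)] The descendent correspondence holds for a cap over a projective toric surface with empty boundary, if the descendents are supported on the section outside the boundary \cite[Section 2]{PP2}.
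\end{enumerate}
Complete intersections without boundary are treated, for even insertions, in \cite{PP2}. On the Gromov-Witten side alone, logarithmic invariants are reconstructed from absolute invariants in \cite{MR3}. That reconstruction is an induction on genus and dimension, which has no analogue for stable pairs.

\subsection{Plan of the paper}

Curves of bounded degree approach the boundary in only finitely many directions. After blowing up strata, we can therefore find boundary divisors which no such curve meets. Deleting these divisors from the boundary changes both theories by terms of lower order. Section \ref{Sdeg} recalls the degeneration formalism, and Section \ref{Schange} makes the deletion precise.

In Section \ref{Storic}, deletion is used to move a descendent to a fixed point outside the boundary, which proves Theorem \ref{Ttoric}. In Section \ref{Sgen}, it is used to separate the boundary components from each other. The main difficulty there comes from tubes, which reappear among their own correction terms. It is resolved in Lemma \ref{Lpin}.

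\section{Degeneration}\label{Sdeg}

\subsection{The defect}

Let $y=\sqrt{-q}$ and $\mathbb K=\Q(i)(y)$. We embed $\mathbb K$ in $\Q(i)((y))$, and in $\Q(i)((u))$ by $y=e^{iu/2}$. The \emph{defect} $\delta_\Lambda(\alpha)$ is the image of $(\PT_\Lambda(\alpha),\overline{\GW}_\Lambda(\alpha))$ in
$$H^*_{\log}(\Ev_{r,\Lambda})\otimes\frac{\Q(i)((y))\oplus\Q(i)((u))}{\mathbb K}\,.$$
The second factor is a vector space over $\mathbb K$. The correspondence is the vanishing of the defect. By Poincar\'e duality, this means $\langle\delta_\Lambda(\alpha),\gamma\rangle=0$ for all insertions $\gamma$.

\subsection{The degeneration formula}

A \emph{degeneration} is a projective family $\cY$ of pairs over a pointed algebraic curve. The total space is nonsingular, the special fiber is reduced, and its union with the horizontal boundary has simple normal crossings. Let $\Sigma_0$ be the dual polyhedral complex. Each rational point $v\in\Sigma_0$ determines a \emph{target} $Y_v$, up to log modification. It is a toric bundle, with full boundary on the fiber, over the stratum dual to the cell containing $v$.

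Given $\Lambda$ and $r$, blow up horizontal strata to make $\Lambda$ transverse. Let $\cE$ be the family of evaluation spaces, formed by logarithmic fiber product over the base. Let $\gamma\in H^*_{\log}(\cE)$, with restriction $\gamma_b$ to a general fiber. For $\bZ=\PT$ and for $\bZ=\overline{\GW}$, the degeneration formula of Maulik and Ranganathan reads
\begin{equation}\label{deg}
\big\langle\bZ_\Lambda(\alpha),\gamma_b\big\rangle=\sum_\Gamma c_\Gamma\int_{\prod_v\Ev_v}\gamma\cdot\Delta_\Gamma\cdot\prod_v\bZ_{\Lambda_v}(\alpha_v).
\end{equation}
The left side is summed over the curve classes with a given image in $\cY$. The notation on the right is as follows.
\begin{itemize}
\item $\Gamma$ is a stable marked Chow 1-complex. It is a graph embedded in $\Sigma_0$, with weighted edges, and with an effective class in the corresponding stratum at each vertex. The markings are placed at vertices. Stability means that there is no unmarked vertex of class 0 which merely subdivides an edge within a cell.
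\item The sum runs over the vertices of a sufficiently fine polyhedral structure on the space of such complexes, and over partitions of the edge weights. A complex which admits no deformation of the same combinatorial type always occurs.
\item Each vertex $v$ acquires a type $\Lambda_v$ of $Y_v$. The class $\Delta_\Gamma$ is the logarithmic diagonal along the bounded edges.
\item After a base change making all these complexes integral, $c_\Gamma$ is the usual nonzero gluing constant attached to the partitions.
\end{itemize}
The index set and the constants are the same in the two theories. The formula also holds equivariantly.

Formula \eqref{deg} comes from two identities of virtual classes, proven in \cite{MR2} for every sufficiently fine polyhedral structure; see \cite[Theorems B and C]{MR2}, and \cite{MR4} for horizontal boundary. The first decomposes the virtual class of the special fiber into pieces indexed by $\Gamma$. The second expresses each piece as the pull-back of the product of the vertex classes along $\Delta_\Gamma$. For stable pairs, markings are added by pulling both identities back to powers of the universal expansion. To obtain \eqref{deg}, choose a structure which maps to the subdivision carrying $\gamma$, and cap the identities with $\gamma$.

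The correction $\GW\mapsto\overline{\GW}$ respects the formula. Indeed, the relative logarithmic tangent bundle restricts to that of $Y_v$. A logarithmic diagonal restricts to the logarithmic diagonal if its markings lie at one vertex, and to zero otherwise.

We always use \eqref{deg} in the same way. If the correspondence is known for every factor of a term, the term has no defect. If it is known for all factors except the one at $v$, the defect of the term is $\langle\delta_{\Lambda_v}(\alpha_v),\gamma_v\rangle$. The \emph{induced insertion} $\gamma_v\in H^*_{\log}(\Ev_v)\otimes\mathbb K$ may be computed in Gromov-Witten theory.

\subsection{Smoothing}

Vanishing cohomology can be handled by monodromy, as in \cite{ABPZ,MR3}.

\begin{Lemma}\label{Lsmooth}
If the correspondence holds for all targets of a degeneration, then it holds for the general fiber.
\end{Lemma}

\begin{proof}
Base change and log modification do not alter the targets. We may thus assume that all strata and all divisor classes of the geometric generic fiber are defined over the base. Distinct effective classes on a very general fiber then have distinct images in $\cY$.

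Fix a log modification of $\cE$ whose general fiber carries both series. Their coefficients are monodromy invariant. By Deligne's theorems \cite{De}, the monodromy representation is semisimple, and every invariant class extends to the total space. So \eqref{deg} shows that the defect pairs to zero with all invariant classes. By semisimplicity, the Poincar\'e pairing is nondegenerate on the invariants. Hence the defect vanishes.
\end{proof}

\subsection{Rigidification}

Let $Y\to B$ be a toric bundle whose fiber $F$ has full boundary, and let $G$ be the torus of $F$. The following is a form of rigidification \cite{MP,MR3,MR4}. We assume $r\geq1$.

\begin{Lemma}\label{Lrig}
\begin{enumerate}
\item[(i)] Let $Y=F\times B$ and $s=\{1\}\times B$. For every $\gamma$, there is a class $\gamma'$ with
$$\langle\delta_\Lambda(\alpha),\gamma\rangle=\langle\delta_\Lambda(\alpha),\gamma'\cdot\ev_1^*[s]\rangle.$$
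The operation $\gamma\mapsto\gamma'$ is linear over classes pulled back from $B^{r+\ell}$, and it preserves supports over $B^{r+\ell}$.
\item[(ii)] Let $Y$ be toric, and let $F$ be the fiber over a fixed point of $B\setminus\dd B$. Let $p\in F$ be an interior point, with stabilizer $T'\subset T$. Suppose the $T'$-equivariant defect annihilates all multiples of $\ev_1^*[p]$. Then the $T$-equivariant defect annihilates all multiples of $\ev_1^*[F]$.
\end{enumerate}
\end{Lemma}

\begin{proof}
The map $(g,z)\mapsto(g,gz)$ is an isomorphism between two log modifications of the constant family $F\times Y\to F$. It translates 1-complexes, and it identifies the corresponding expansions after tube components are inserted. So it induces an isomorphism between subdivisions of the product of $F$ with either moduli space. The obstruction theories, the descendent classes, the logarithmic tangent bundle, and the logarithmic diagonals are all preserved. Writing $a:F\times\Ev\dashrightarrow\Ev$ for the action, we obtain
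$$a^*\bZ_\Lambda(\alpha)=\mathrm{pr}_2^*\,\bZ_\Lambda(\alpha)\in H^*_{\log}(F\times\Ev)$$
in both theories.

In case (i), $a$ identifies $F\times\ev_1^{-1}(s)$ with $\Ev$ up to log modification. We take $\gamma'=\mathrm{pr}_{2*}a^*\gamma$, pulled back along the projection $\Ev\to\ev_1^{-1}(s)$.

In case (ii), $a$ identifies $F\times\ev_1^{-1}(p)$ with $\ev_1^{-1}(F)$. The identification is equivariant for $T=G\times T'$, where $G$ acts on the first factor and $T'$ on the second. So $\mathrm{pr}_{2*}a^*\gamma$ is a combination of $T'$-equivariant classes with coefficients in $H^*_G(\mathrm{pt})$.
\end{proof}

\section{Changing the boundary}\label{Schange}

\subsection{Extending insertions}\label{ext}

In the degenerations below, the target at the origin of $\Sigma_0$ is the pair we wish to study. We need to extend an insertion $\gamma_0$ of this pair to the family.

There is a natural rational map from $\cE$ to the evaluation space $\Ev$ of the pair, which is a morphism of logarithmic schemes on an open set $U$. Let $\Ev'$ be a log modification carrying $\gamma_0$. Choose a log modification $\cE'$ of $\cE$ such that $\cE'\dashrightarrow\Ev'$ is regular over $U$. Pull $\gamma_0$ back to a resolution of the graph, and push forward to $\cE'$. We call the result an \emph{extension} of $\gamma_0$. Over $U$, it is the ordinary pull-back.

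For the deformation to the normal cone of a center $Z$, the set $U$ is the locus where no point lies on the strict transform of $Z\times\C$.

\subsection{Nonsingular divisors}

The next result adapts the comparison of relative and absolute invariants in \cite{MP,HLR}; compare also \cite{PP2}.

\begin{Lemma}\label{Linv}
Let $\dd Y$ be nonsingular. Let $Z\subset Y$ be connected and nonsingular of codimension $c$, and disjoint from $\dd Y$. Let $Y'$ be the blow-up along $Z$, with exceptional divisor $E$, and let $P=\PP(N_Z\oplus\cO)$. Assume the correspondence for $(P|E)$, and for the tubes given by the normal bundles of $E$ and of the components of $\dd Y$. Then the correspondence holds for $(Y|\dd Y)$ if and only if it holds for $(Y'|\dd Y+E)$.
\end{Lemma}

\begin{proof}
Deform $Y$ to the normal cone of $Z$. Lemma \ref{Lsmooth} gives one direction. For the other, assume the correspondence for $(Y|\dd Y)$. We argue by induction on $r$, and then on the degree of the image $\beta$ of the curve class in $Y$.

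Fix the legs on $\dd Y$, and an insertion $\gamma_0$ for the markings and these legs. Since $E$ has no boundary, the legs on $E$ take their insertions in the Fock space
$$\cF=\mathrm{Sym}\Big(\bigoplus_{n\geq1}H^*(E)\Big),$$
which is graded by total contact order. Only contact orders up to some $N$ occur for $\beta$.

A \emph{probe} is a product of descendents $\tau_k(\theta)$, with $\theta\in H^*(Z)$ pushed forward to the strict transform of $Z\times\C$. Apply \eqref{deg} to an extension of $\gamma_0$ multiplied by a probe. The markings of the probe lie at the vertex $P$. By induction, a term has no defect unless the origin carries the $r$ original markings and the whole class $\beta$. An unmarked tube acts as the identity \cite[Section 3.1.2]{MOOP}. So the defect of $Y'$, contracted with $\gamma_0$, annihilates the vector of $(\cF/\cF_{>N})\otimes\mathbb K$ given by the fiber class theory of $(P|E)$ with the probe.

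It remains to show that these vectors span. By \eqref{tri}, we may use the uncorrected Gromov-Witten series. After rescaling, a connected curve of genus $g$ with $\ell\geq1$ legs and $m$ markings has weight $u^{2g-2+\ell+m}$. The exponent is positive unless $g=0$ and
$$(\ell,m)=(1,0),\ (2,0),\ \text{or}\ (1,1).$$
An unmarked curve of degree $n$ has virtual dimension $cn+\ell$. It evaluates to a variety of dimension $3-c+\ell(c-1)$. Hence the case $(2,0)$ contributes nothing, and the case $(1,0)$ contributes only for $c=n=1$. The latter contribution is multiplication by an exponential, which is invertible on $\cF/\cF_{>N}$. We divide by it.

Modulo $u$, what remains is the symmetric algebra of the map
$$\tau_k(\theta)\mapsto(\theta\cdot\epsilon_{k,n})_{n\geq1},\qquad\epsilon_{k,n}\in H^{2(k-c(n-1))}(E).$$
Write $k=c(n-1)+j$ with $0\leq j<c$. Then $\epsilon_{k,n'}=0$ for $n'>n$. On a fiber $\PP^{c-1}$, the class $\epsilon_{k,n}$ is a nonzero multiple of the $j^{th}$ power of the hyperplane class, by the evaluation of the genus 0 two-point invariants of $(\PP^c|\PP^{c-1})$ in \cite[Section 7]{HLR}. By Leray-Hirsch, the map is onto $\bigoplus_{n\leq N}H^*(E)$. The vectors therefore span modulo $u$, and so they span.
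\end{proof}

\begin{Lemma}\label{LP3}
Let $H\subset\PP^3$ be a toric plane, and let $o$ be the fixed point outside $H$. The $T$-equivariant correspondence holds for $(\PP^3|H)$ when every marking carries the class $[o]$.
\end{Lemma}

\begin{proof}
Repeat the proof of Lemma \ref{Linv} with $Y=\PP^3$ and $Z=H$, using the ordinary double point degeneration formula. The general fiber is covered by (B). The original markings stay at the origin, so the cap carries only the probe and is covered by (C). A minor which is nonzero in ordinary cohomology is also nonzero equivariantly, so the probes still span.
\end{proof}

\subsection{Deleting divisors}\label{del}

Let $I$ be a set of components of $\dd Y$, with sum $D_I$. Blow up $Y\times\C$ along the strata of $D_I\times\{0\}$, in order of increasing dimension. Take the strict transform of $(\dd Y-D_I)\times\C$ as horizontal boundary. We obtain a degeneration of $(Y|\dd Y-D_I)$, the \emph{deletion} of $I$, with
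$$\Sigma_0=\{x\in\Sigma(Y)\ :\ x_i\leq1\text{ for }i\in I\}.$$

The target at the origin is $(Y|\dd Y)$. Suppose $v$ is interior to a cone $\sigma$ of $\Sigma(Y)$. Then $Y_v$ is the fiber product, over the stratum of $\sigma$, of the bundles $\PP(N_{D_i}\oplus\cO)$ for the rays of $\sigma$. The $i^{th}$ factor is a cap if $i\in I$ and $x_i(v)=1$, and a tube otherwise.

If we keep all of $\dd Y\times\C$ in the boundary instead, we obtain a log modification of the constant family. We call it the \emph{trivial degeneration}. Its targets are among those of the deletion.

Let $\beta_v$ be the image in $Y$ of the class at a vertex $v$. These classes are effective and sum to $\beta$. Slopes are counted with edge weights. The balancing condition
\begin{equation}\label{bal}
\sum_{e\ni v}(\text{outgoing slope of }x_i\text{ along }e)=\beta_v\cdot D_i
\end{equation}
holds in both degenerations, with one exception: the case $i\in I$, $x_i(v)=1$ in the deletion.

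\begin{Lemma}\label{Lmax}
Let $i\in I$, and suppose $\beta_v\cdot D_i=0$ for all vertices of $\Gamma$. Then, in either degeneration, $x_i$ is constant on each connected component of $\Gamma$.
\end{Lemma}

\begin{proof}
The slope of $x_i$ on every leg is zero. So the left sides of \eqref{bal} add up to zero. They vanish individually, except perhaps at vertices of the deletion with $x_i=1$, where all outgoing slopes are at most 0. Hence they vanish there too. Now apply the maximum principle.
\end{proof}

Fix an ample class on $Y$ and an integer $d$. Let $Y_1$ be a log modification, and let $I$ be a set of components of $\dd Y_1$. We call $(Y_1,I)$ \emph{adapted to} $d$ if every type of degree at most $d$ is transverse on $Y_1$ and has no leg on a component in $I$. Adapted data are easy to find. Choose an iterated blow-up of strata $Y_0$ on which these finitely many types are transverse. Then any further log modification $Y_1$, with any set $I$ of divisors exceptional over $Y_0$, is adapted.

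We fix an ample class on $Y_1$, and call the degree of a type with respect to it the \emph{height}.

\begin{Lemma}\label{Ldel}
Let $(Y_1,I)$ be adapted to $d$, let $\Lambda$ have degree at most $d$, and let $\gamma$ extend an insertion $\gamma_0$ to the deletion of $I$. Then \eqref{deg} has the form
$$\big\langle\bZ_\Lambda^{(Y_1|\dd Y_1-D_I)}(\alpha),\gamma_b\big\rangle=\big\langle\bZ_\Lambda^{(Y|\dd Y)}(\alpha),\gamma_0\big\rangle+\cdots.$$
In each omitted term, the type at the origin has degree at most $d$. Moreover, it has smaller height than $\Lambda$, or it carries fewer than $r$ markings.
\end{Lemma}

\begin{proof}
The degree and the height at the origin are at most those of $\Lambda$. Suppose the heights are equal and all markings are at the origin. Then every other vertex has class 0 in $Y_1$, so Lemma \ref{Lmax} applies to all $i\in I$.

On a component of $\Gamma$ which misses the origin, all the functions $x_j$ are balanced. Such a component has no legs, so it is a single point of class 0, which is excluded. Therefore $\Gamma$ is connected, and $x_i=0$ on $\Gamma$ for $i\in I$.

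The type at the origin is transverse, so its edges run along rays. At a further vertex on the ray of $D_j$, the functions $x_k$ with $k\neq j$ vanish and are balanced. Their outgoing slopes are nonnegative, and hence zero. Such a vertex merely subdivides the ray, contrary to stability. So $\Gamma$ has only one vertex, and it gives the displayed term.
\end{proof}

Induction on $r$, and then on the height, yields the following consequence.

\begin{Corollary}\label{Cdel}
Suppose that for every $d$ there are adapted data $(Y_1,I)$ such that the correspondence holds for $(Y_1|\dd Y_1-D_I)$ and for all targets $Y_v$, $v\neq0$, of the deletion. Then it holds for $(Y|\dd Y)$.
\end{Corollary}

\subsection{Products}

Let $Y=F\times B$ with $F=\bG^j$ and $j=1$ or $2$. Then $\Sigma(Y)=\R^j\times\Sigma(B)$. We call the points of $\R^j\times\{0\}$ \emph{central}, and the directions of $\R^j$ \emph{vertical}. The target at every central point is $Y$ itself, so Corollary \ref{Cdel} gives nothing. We need two substitutes.

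The \emph{base degree} of a type is the degree of its image in $B$, for a fixed ample class.

\begin{Lemma}\label{Lbase}
Let $(B_1,I)$ be adapted to $n$ for the pair $B$. Suppose the correspondence holds for $F\times(B_1|\dd B_1-D_I)$, and for $F\times B_v$ for all targets $B_v$, $v\neq0$, of the deletion of $I$. Then it holds for all types of $F\times B$ of base degree at most $n$.
\end{Lemma}

\begin{proof}
Let $\|\Lambda\|$ be the sum of the $\ell^1$-norms of the projections of the legs to $\R^j$. We use induction on the height of the class in $B_1$, and then on $\|\Lambda\|$.

Multiply the deletion and the trivial degeneration of $B_1$ by $F$. The complexes contained in the region $\{x_i<1,\ i\in I\}$ are the same for the two families. Choose polyhedral structures which agree on them, and subtract the two instances of \eqref{deg}. By Section \ref{ext}, the terms of these complexes cancel. What is left expresses the difference between the theories of $F\times(B_1|\dd B_1-D_I)$ and $F\times B$ through complexes on which some $x_i$ reaches 1.

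Let $v$ be a central vertex of such a complex, and suppose its class in $B_1$ has full height. All other vertices then have class 0 in $B_1$. By Lemma \ref{Lmax}, $\Gamma$ has a component not containing $v$. That component is nonconstant of base degree 0, so it has a vertical leg.

The coordinates of $\R^j$ are balanced at every vertex. Comparing their fluxes through level sets, we see that $\|\Lambda_v\|$ is at most the total norm of the legs of the component of $v$. Hence $\|\Lambda_v\|<\|\Lambda\|$. Every factor of every remaining term is therefore known.
\end{proof}

\begin{Lemma}\label{Lpin}
The correspondence holds for $Y=F\times B$ under the following assumptions.
\begin{enumerate}
\item[(i)] It holds for types of base degree 0.
\item[(ii)] For each type of $B$ with class $\beta\neq0$, there is $\eta\in H^2_c(B\setminus\dd B)$ with $\eta\cdot\beta\neq0$.
\item[(iii)] For every $d$, there are adapted data $(Y_1,I)$ with $D_I$ lying over $\dd B$, such that the correspondence holds for $(Y_1|\dd Y_1-D_I)$ and for all noncentral targets of the deletion.
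\end{enumerate}
\end{Lemma}

\begin{proof}
We use induction on the base degree $n>0$. A term in Lemma \ref{Ldel} has no defect unless some central vertex $v_*$ has base degree $n$. In that case all other vertices have base degree 0, and the correspondence is known for them. The problem is that $v_*$ need not be the origin.

\medskip\noindent\emph{Step 1: supports.}
Let $V$ be the set of vertical legs of a type. Let $\mathsf F_f$ be the space of insertions which are supported over a closed semialgebraic set $W\subset B^V$ of real dimension at most $f$. Every insertion lies in some $\mathsf F_f$, and $\mathsf F_f=0$ for $f<0$. An extension of a class supported over $W$ is again supported over $W$.

To compute the insertion induced at $v_*$, consider stable maps at the other central vertices. They have base degree 0, so all their edges are vertical. Glue their connected components along the bounded edges which do not end at $v_*$. Call the resulting connected curves \emph{pieces}. Each piece maps to a single point of $B$.

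Every piece contains a vertical leg of $\Lambda$. Otherwise all its ends would be attached to $v_*$, and a component of the piece at maximal Euclidean distance from $v_*$ could not be balanced. It follows that each vertical edge at $v_*$ has the same image in $B$ as some vertical leg of $\Lambda$. So the induced insertion is supported over a finite union of images of $W$ under maps which repeat or forget coordinates. In particular, it lies in $\mathsf F_f$.

\medskip\noindent\emph{Step 2: no markings.}
We prove by induction on $f$, for all types of base degree $n$ at once, that
\begin{equation}\label{two}
\big\langle\delta_\Lambda(1),\,\gamma\cdot\ev_1^*([s]\,\eta)\big\rangle=0
\qquad\text{and}\qquad
\big\langle\delta_\Lambda(\emptyset),\gamma\big\rangle=0
\end{equation}
for all $\gamma\in\mathsf F_f$ and $\eta\in H^2_c(B\setminus\dd B)$. Here $\delta_\Lambda(1)$ has a single primary marking. The first equation implies the second. Indeed, by (ii) and the divisor equation, we may add a primary marking with insertion $\eta$ and then apply Lemma \ref{Lrig}(i).

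For the first equation, fix adapted data and use induction on the height. Apply Lemma \ref{Ldel} to an extension of $\gamma$ multiplied by $\ev_1^*([s]\,\eta)$. The class $[s]\,\eta$ has compact support in $Y\setminus\dd Y$, so the marking lies at the origin.

If $v_*$ is the origin, then in an omitted term it has smaller height. By Step 1, the induced insertion is $\ev_1^*([s]\,\eta)$ times a class in $\mathsf F_f$. So the term has no defect.

If $v_*$ is not the origin, then it is unmarked, and the marking lies on a piece. Represent $\eta$ by a compact semialgebraic cycle of real codimension 2 in $B\setminus\dd B$, in general position with respect to the projections $W\to B$. The piece containing the marking has a vertical leg of $\Lambda$, and this leg must map to the cycle. In Step 1, we may therefore replace $W$ by a subset of dimension at most $f-2$. The term has no defect, by the second equation of \eqref{two} for $f-2$.

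The left side in Lemma \ref{Ldel} has no defect by (iii). This proves \eqref{two}.

\medskip\noindent\emph{Step 3: markings.}
Now use induction on $r\geq1$. By Lemma \ref{Lrig}(i), it suffices to treat multiples of $\ev_1^*[s]$. Apply Lemma \ref{Ldel} again. A term in which $v_*$ has fewer than $r$ markings has no defect. If $v_*$ has all the markings, the factor $[s]$ forces $v_*$ to be the origin. The induced insertion is then again a multiple of $\ev_1^*[s]$, and induction on the height completes the proof.
\end{proof}

\section{Proof of Theorem 1}\label{Storic}

\subsection{The induction}

All degenerations in this section are toric, so all their targets are toric pairs. We use induction on $r$. The case $r=0$ is (A). For $r\geq1$, a term of \eqref{deg} then has no defect unless one vertex carries all the markings.

The \emph{rank} of a $T$-fixed point $z\in Y$ is the number of boundary components through $z$. After localization, the identity of $H^*_T(Y)$ is a combination of fixed point classes. So it is enough to prove the following statement for $0\leq j\leq3$:
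\begin{itemize}
\item[$(*_j)$] For every toric pair and every fixed point $z$ of rank $j$, the defect annihilates all multiples of $\ev_1^*[z]$.
\end{itemize}
The evaluation spaces are toric, so every class equivariant for a subtorus lifts to $T$. Hence $(*_j)$ implies the same statement for each subtorus.

\subsection{Rank 0}

Let $z$ have rank 0. By localization, we may assume the insertion is a multiple of $\prod_k\ev_k^*[z_k]$, for fixed points $z_k$ with $z_1=z$. Deform to the normal cone of $z$, and extend each $[z_k]$ by the corresponding section. The markings with $z_k=z$ lie at the vertex $(\PP^3|H)$, with insertion $[o]$. No other marking lies there.

If some $z_k\neq z$, no vertex carries all the markings. Otherwise Lemma \ref{LP3} applies. This proves $(*_0)$.

\subsection{Moving to the interior}

Let $z$ have rank $j\geq1$, and assume $(*_{j-1})$. Let $B$ be the stratum of codimension $j$ containing $z$. Blow up $B\times\{0\}$ in $Y\times\C$, keeping the whole boundary, and extend $[z]$ by its section.

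A vertex carrying the first marking must map to a stratum through the limit of $z$. Its target is therefore a toric bundle over $B$, whose fiber has dimension $j$ and full boundary. The induced insertion is a multiple of $\ev_1^*[F]$, where $F$ is the fiber over $z$.

We rename this target $Y$. Let $p\in F$ be an interior point, with stabilizer $T'$. Note that $p\notin\dd Y$ and that $T'$ fixes $F$ pointwise. By Lemma \ref{Lrig}(ii), it suffices to prove
\begin{equation}\label{pinned}
\big\langle\delta_\Lambda(\alpha),\gamma\cdot\ev_1^*[p]\big\rangle=0
\end{equation}
in $T'$-equivariant cohomology. Fix $d$, and an iterated blow-up of strata $Y_0$ on which all types of degree at most $d$ are transverse.

\subsection{Ranks 2 and 3}

If $j\geq2$, there are two components of $\dd Y_0$ whose intersection meets the strict transform of $F$. Let $Y_1$ be the blow-up of their intersection, with exceptional divisor $D$. Then $(Y_1,\{D\})$ is adapted to $d$.

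Choose a $T$-fixed point $z'\in D$ on the strict transform of $F$. It has rank $j-1$ in the toric pair $(Y_1|\dd Y_1-D)$. Since $p$ and $z'$ lie on a connected subvariety fixed by $T'$,
$$[p]=[z']\in H^*_{T'}(Y_1).$$

Apply Lemma \ref{Ldel} to an extension of $\gamma$ multiplied by $\ev_1^*[p]$. The left side has no defect, by $(*_{j-1})$. On the right side, the first marking is always at the origin, with insertion $[p]$. Induction on the height proves \eqref{pinned}.

\subsection{Rank 1}

If $j=1$, the line $F$ ends at a fixed point $w$ which lies on a single component $D$ of $\dd Y_0$. There may be legs on $D$, so we cannot delete it. Instead, let $Y'$ be the blow-up of $Y_0$ at $w$, with exceptional divisor $E$. Give $Y'$ the strict transform of $\dd Y_0$ as boundary. The strict transform of $F$ meets $E$ in a fixed point $z'$ of rank 0, and $[p]=[z']$ in $H^*_{T'}(Y')$. So \eqref{pinned} holds for $Y'$, by $(*_0)$.

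We claim that the conclusion of Lemma \ref{Ldel} holds with $Y'$ on the left side, for the class $\beta$ with $\beta\cdot E=0$, and with heights measured on $Y_0$. Given the claim, induction on the height proves \eqref{pinned} for $Y$ as before.

Deform $Y_0$ to the normal cone of $D$, keeping the whole boundary, and then blow up the section through $w$. The general fiber is $Y'$. The special fiber is $Y_0\cup_D\widetilde P$, where $\widetilde P$ is the tube over $D$ blown up at a point of its outer section. Let $\widetilde D\to D$ be the blow-up at $w$, with exceptional curve $e$. We extend insertions as in Section \ref{ext}, using the map $\widetilde D\to D$ for the legs on $\widetilde D$.

Consider a term in which the origin has full height and all the markings. All other vertices have class 0 in $Y_0$. At these vertices, the functions $x_k$ with $D_k\neq D$ are balanced. The function of $D$ is also balanced, except possibly on the ray of $D$. As in Lemma \ref{Ldel}, the complex $\Gamma$ lies on the rays, and any further vertex is $\widetilde P$ or lies beyond $\widetilde P$ on the ray of $D$.

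A vertex beyond $\widetilde P$ is a tube over $\widetilde D$. By stability, its class is a positive multiple of $e$. A connected curve there with $\ell$ legs, whose image has class $ke$ with $k>0$, has virtual dimension $\ell+k$. It evaluates to $e^\ell$, so its class vanishes. Only the vertex $\widetilde P$ remains, with a fiber class of degree 0 against $E$.

We compute the class of $\widetilde P$ in Gromov-Witten theory, pushing all evaluations forward to $D$. A connected curve of fiber class, with $\ell$ legs and degree $k$ against $E$, has virtual dimension $\ell-k$. If $k<0$, the curve lies over $w$ and the virtual dimension is positive, so the push-forward is zero. The degrees $k$ of the components add up to 0. Hence they all vanish.

Each component now has legs at both ends, so $\ell\geq2$. Its evaluation factors through the logarithmic diagonal $D\to D^\ell$, which has dimension 2. So $\ell=2$, and the class is a multiple of the diagonal. The multiple may be computed over a general point of $D$, where $\widetilde P$ is the ordinary tube. Thus $\widetilde P$ acts as the ordinary tube does, namely as the identity. The claim follows, and Theorem \ref{Ttoric} is proven. \qed

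\section{Proofs of Theorems 2 and 3}\label{Sgen}

\subsection{Overview}

Let $S$ be a surface and $A\subset\Pic(S)$ a subgroup. For an iterated blow-up $S'\to S$ of points, let $A^+\subset\Pic(S')$ be generated by $A$ and the exceptional curves. For a component $D$ of $\dd Y$, we call $A\subset\Pic(D)$ \emph{admissible} if it contains an ample class, the normal bundle of $D$, and the components of $\dd D$. From now on, \emph{ruled} means birationally ruled.

Theorems \ref{Tred} and \ref{Tci} will be deduced from two results.

\begin{Proposition}\label{Pcurve}
The correspondence holds for every toric bundle over a pair of dimension 1.
\end{Proposition}

\begin{Proposition}\label{Pred}
Let $(Y|\dd Y)$ be a pair, with an admissible subgroup $A_i$ for each $D_i$. The correspondence for $(Y|\dd Y)$ follows from the correspondence for all pairs $(X|\dd X)$ such that:
\begin{enumerate}
\item[(i)] $X$ is birational to $Y$ or to some $\PP^1\times D_i$,
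\item[(ii)] $\dd X$ is nonsingular,
\item[(iii)] each component of $\dd X$ is ruled, or is an iterated blow-up of some $D_i$ with normal bundle in $A_i^+$.
\end{enumerate}
\end{Proposition}

Theorem \ref{Tred} is an immediate consequence of Proposition \ref{Pred}.

The \emph{barycentric blow-up} $Y_1\to Y_0$ of a pair is the blow-up of the triple points of the boundary, followed by the blow-up of the strict transforms of its double curves. The exceptional components of $\dd Y_1$ are called \emph{new}, and the others \emph{old}. The old components are pairwise disjoint. A new component is a toric surface or a split $\PP^1$-bundle over a double curve.

\subsection{Blow-ups}

\begin{Lemma}\label{Lblow}
Let $Y'$ be the blow-up of $Y$ at a point or along a nonsingular curve $Z$. In the second case, assume the correspondence for toric bundles over $(Z|\emptyset)$. Then the correspondence holds for $(Y|\emptyset)$ if and only if it holds for $(Y'|\emptyset)$.
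\end{Lemma}

\begin{proof}
Apply Lemma \ref{Linv} to the center in $Y$, and to $E\subset Y'$. Both statements are equivalent to the correspondence for $(Y'|E)$. The auxiliary pairs are toric for a point. For a curve, they deform to toric bundles over $Z$, since $N_Z$ deforms to a split bundle.
\end{proof}

Call a pair \emph{elementary} if its boundary is a disjoint union of rational surfaces, and the 3-fold is obtained from a toric 3-fold by blowing up points and nonsingular rational curves.

\begin{Lemma}\label{Lelem}
The correspondence holds for elementary pairs.
\end{Lemma}

\begin{proof}
Toric bundles over $\PP^1$ are toric, so Lemma \ref{Lblow} settles the case of empty boundary. A rational surface with a line bundle deforms to a toric surface with a line bundle. By Theorem \ref{Ttoric}, the correspondence holds for all caps and tubes over it. Now add the boundary components one at a time, using Lemma \ref{Linv}.
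\end{proof}

\subsection{Product tubes}

\begin{Lemma}\label{Ltube}
Let $B$ be a pair of dimension 2, in which every boundary component meets another one. The correspondence holds for $\bG\times B$ if it holds for:
\begin{enumerate}
\item[(i)] toric bundles with fiber $\bG^2$ over $(C|\dd C)$, and all toric bundles over $(C|\emptyset)$, for each component $C$ of $\dd B$,
\item[(ii)] the following pairs with nonsingular boundary, for each iterated blow-up of strata $B_1\to B$. The 3-fold is an iterated blow-up of $\PP^1\times B_1$ along curves isomorphic to components of $\dd B_1$. The boundary consists of ruled surfaces over such curves and of two copies of $B_1$, whose normal bundles lie in the span of the components of $\dd B_1$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Fix $n$. Choose an iterated blow-up of strata $B_0$ on which all types of $B$ of degree at most $n$ are transverse. Blow up further corners until the components of $\dd B_0$ are disjoint and have negative self-intersection. Call the result $B_1$, and let $I$ be the set of curves exceptional over $B_0$.

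The targets $\bG\times B_v$ in Lemma \ref{Lbase} are toric or are covered by (i). So it suffices to treat $\bG\times B'$, where
$$B'=(B_1|\dd B_1-D_I).$$
The boundary of $B'$ is a disjoint union of negative curves. We verify the three assumptions of Lemma \ref{Lpin}.

The first follows from Lemma \ref{Lbase}, with $n=0$ and with all of $\dd B'$ deleted.

For the second, let $\beta\neq0$ be the class of a type. Suppose $\beta=\sum m_CC$ in rational homology, where $C$ runs over the components of $\dd B'$. Since $\beta\cdot C\geq0$, all $m_C\leq0$, which is impossible for an effective class. So some class in $H^2(B_1)$ vanishes on every $C$ but not on $\beta$. It lifts to $H^2_c(B'\setminus\dd B')$.

For the third, take the barycentric blow-up of a sufficiently fine iterated blow-up of strata of $\bG\times B'$. Delete the new components, all of which lie over $\dd B'$. The resulting pair is covered by (ii). The noncentral targets are toric bundles over the components of $\dd B'$, and these curves have no boundary. So the targets are toric or are covered by (i).
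\end{proof}

\subsection{Proof of Proposition 1}

\subsubsection{An auxiliary pair}\label{aux}

Let $F$ be any toric surface pair. Let $Y_0$ be an iterated blow-up of strata of $F\times\Pi$, with barycentric blow-up $Y_1$. Let $I$ consist of the new components lying over $0,1,\infty$. We claim that the correspondence holds for
$$Y'=(Y_1|\dd Y_1-D_I).$$

The components of $\dd Y'$ over $0,1,\infty$ are toric surfaces, disjoint from the rest of $\dd Y'$. Any other component $S$ is fibered over $\PP^1$. It has a fiberwise $\C^*$-action with two disjoint fixed sections, and $\dd S$ is a union of some of these sections. So $\dd Y'$ has no triple points, and its double curves are copies of $(\PP^1|\emptyset)$.

The surface $S$ is obtained from a Hirzebruch surface by blowing up $\C^*$-fixed points. Move the centers, one at a time, to fixed points of the 2-dimensional torus, keeping each center on or off a given boundary section. This is possible because the first center lies on one of the two sections, and after it is blown up there is always a torus fixed point off both. Hence $(S|\dd S)$, with any line bundle, deforms to a toric pair.

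Now apply Corollary \ref{Cdel} to $Y'$, deleting the new components of barycentric blow-ups. The targets at $v\neq0$ deform to toric pairs. The pairs left after the deletion are elementary. The claim follows.

Note also that, in the deletion of $I$ from $Y_1$, the targets over nonzero points of $\Sigma(\Pi)$ are toric.

\subsubsection{Products with $\Pi$}

First consider $\bG^2\times\Pi$. We apply Lemma \ref{Lpin}. Assumption (i) follows from Lemma \ref{Lbase} by deleting $0,1,\infty$, since all the pairs which then occur are toric. For (ii), take the class of a point. Assumption (iii) is Section \ref{aux}.

Next consider $\bG\times\bA\times\Pi$. We apply Lemma \ref{Ltube} to $B=\bA\times\Pi$. A bundle with fiber $\bG^2$ over $\Pi$ has a common log modification with the product, because its torsor is trivial away from $0,1,\infty$. The other bundles in (i) are toric, and the pairs in (ii) are elementary.

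Now let $F'$ be a tube over a toric pair of dimension 1. If the base has nonempty boundary, then $F'$ has a common log modification with $\bG^2$ or $\bG\times\bA$. If not, degenerate the base to two lines and use Lemma \ref{Lsmooth}. Either way, the correspondence holds for $F'\times\Pi$.

Finally, let $F$ be an arbitrary toric surface pair. Apply Corollary \ref{Cdel} with the data of Section \ref{aux}. Each target at $v\neq0$ is toric or of the form $F'\times\Pi$. So the correspondence holds for $F\times\Pi$.

\subsubsection{Arbitrary curves}

Up to deformation, a toric bundle over $(C|\dd C)$ is determined by its fiber, the genus of $C$, the number of boundary points, and the degrees of two line bundles. Degenerate $(C|\dd C)$ to a nodal union of lines, each with at most three special points, and one with at most two. Take the line bundles to be multiples of a section through the latter line. Every target is then toric, or is the product of a toric surface pair with $\Pi$. Lemma \ref{Lsmooth} completes the proof. \qed

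\subsection{Proof of Proposition 2}

We first treat the tube over a component $(D_i|\dd D_i)$. Write its normal bundle as $\cO(Z_1-Z_2)$, where $Z_1$ and $Z_2$ are general very ample curves with classes in $A_i$. Let
$$B=(D_i|\dd D_i+Z_1+Z_2).$$
The tube over $B$ has a common log modification with $\bG\times B$. It satisfies the correspondence by Lemma \ref{Ltube}: assumption (i) is Proposition \ref{Pcurve}, and (ii) is part of our hypothesis.

Now delete the preimages of $Z_1$ and $Z_2$. This is a degeneration of the tube over $(D_i|\dd D_i)$. Its targets are the tube over $B$ and toric bundles over curves or points. By Lemma \ref{Lsmooth}, the correspondence holds for the tube over $(D_i|\dd D_i)$.

Finally, apply Corollary \ref{Cdel} to $Y$, deleting the new components of barycentric blow-ups. The pairs left after the deletion satisfy (i)--(iii). Up to log modification, a target at $v\neq0$ is the tube over some $(D_i|\dd D_i)$, a toric bundle over a curve, or a toric pair. All of these are now known. \qed

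\subsection{Proof of Theorem 3}

By Proposition \ref{Pcurve}, Lemma \ref{Lblow} applies to every center. By weak factorization \cite{AKMW}, the correspondence for $(Y|\emptyset)$ then depends only on the birational class of $Y$.

Call $(S,A)$ \emph{good} if the correspondence holds for $\PP(L\oplus\cO)\to S'$, with any union of the two sections as boundary, for every iterated blow-up $S'\to S$ and every $L\in A^+$.

\begin{Lemma}\label{Lruled}
If $S$ is ruled, then $(S,\Pic(S))$ is good.
\end{Lemma}

\begin{proof}
Since $h^{2,0}=0$, line bundles extend over deformations, after base change. Rational surfaces deform to toric surfaces. An irrational ruled surface deforms to a split $\PP^1$-bundle over a curve $C$, blown up repeatedly at $\C^*$-fixed points of one fiber. Degenerate $C$ to $C\cup\PP^1$, with this fiber over $\PP^1$. The targets of the resulting degeneration of $\PP(L\oplus\cO)$ are toric pairs and toric bundles over $C$. Apply Lemma \ref{Lsmooth}.
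\end{proof}

\begin{Lemma}\label{Lgood}
Suppose the correspondence holds for $(Y|\emptyset)$, and each $D_i$ is good for some admissible subgroup. Then the correspondence holds for $(Y|\dd Y)$.
\end{Lemma}

\begin{proof}
Let $(X|\dd X)$ be as in Proposition \ref{Pred}. The correspondence holds for $(X|\emptyset)$ by birational invariance. The caps and tubes over the components of $\dd X$ are covered by the hypothesis and Lemma \ref{Lruled}. Add the components one at a time, using Lemma \ref{Linv}.
\end{proof}

\begin{Lemma}\label{Lci}
If $S\subset\PP^N$ is a nonsingular complete intersection surface with hyperplane class $H$, then $(S,\Z H)$ is good.
\end{Lemma}

\begin{proof}
We use induction on the degree, starting from $\PP^2$. By deformation invariance, the equations may be taken general. Replace an equation $f$ of degree at least 2 by
$$tf=g_1g_2,$$
with $g_1$ and $g_2$ general of positive degree, and blow up one component of the special fiber. We obtain a degeneration to $S_1\cup_CS_2$. Each $S_k$ is a blow-up of a complete intersection of smaller degree, and the class of $C$ on $S_k$ lies in $(\Z H)^+$.

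An iterated blow-up of $S$ deforms to a blow-up at distinct points, which we extend by sections through $S_1\setminus C$. A line bundle in $(\Z H)^+$ extends as the same combination of $H$ and exceptional divisors.

The targets of the resulting degeneration of $\PP(L\oplus\cO)$ are toric bundles over $C$, and $\PP^1$-bundles over blow-ups of $(S_k|C)$. Proposition \ref{Pcurve} applies to the former. Lemma \ref{Lgood} applies to the latter, by induction and Lemma \ref{Lruled}. We conclude by Lemma \ref{Lsmooth}.
\end{proof}

Let $Y$ be a nonsingular complete intersection 3-fold. We prove the correspondence for $(Y|\emptyset)$ by induction on the degree, starting from $\PP^3$. The same pencil as above gives a degeneration to $Y_1\cup_SY_2$, as in \cite{MP,PP2}. Each $Y_k$ is birational to a complete intersection of smaller degree. The surface $S$ is a complete intersection, and its normal bundles are multiples of $H$. By Lemmas \ref{Lgood} and \ref{Lci}, the correspondence holds for $(Y_k|S)$ and for the tube over $S$. Lemma \ref{Lsmooth} completes the induction.

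Now let $\dd Y$ be any simple normal crossings divisor. By the Lefschetz theorem and projective normality, each $D_i$ is cut out on $Y$ by a hypersurface. So $D_i$ is a complete intersection surface. The curves $D_i\cap D_k$ are ample on $D_i$, and hence connected. Therefore $\Z H$ is admissible, and part (i) follows from Lemmas \ref{Lgood} and \ref{Lci}.

In part (ii), the correspondence for $(Y|\emptyset)$ follows by birational invariance from part (i), or from Proposition \ref{Pcurve} for $C\times\PP^2$. Lemmas \ref{Lruled} and \ref{Lgood} finish the proof. \qed

\subsection{Remaining cases}

We have not proven the conjecture of \cite{MR2} for every pair. By Theorem \ref{Tred}, what remains is exactly the case of nonsingular boundary. By Lemma \ref{Lgood}, it would suffice to treat 3-folds without boundary, together with caps and tubes over surfaces without boundary.

\end{document}
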